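\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\def\R{\mathbb R}
\def\O{\Omega}
\def\S{\Sigma}
\def\p{\partial}
\def\sm{\setminus}
\DeclareMathOperator\Int{Int}
\DeclareMathOperator\Fr{Fr}
\DeclareMathOperator\cl{cl}
\DeclareMathOperator\cat{cat}
\DeclareMathOperator\Crit{Crit}

\title{Shortest splittings of cobordisms of manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study how many left and right product cobordisms are needed to assemble a cobordism of manifolds with boundary. We remove the interior handles and the assumptions on the ends from the splitting theorem of Borodzik, N\'emethi and Ranicki, and find the best bound that depends only on the dimension. Our main result is that, in every dimension, the least number of products lies between $2\kappa-2$ and $2\kappa+6$, where $\kappa$ is a Lusternik--Schnirelmann category of the cobordism. As an application, every closed connected manifold $W$ other than a homotopy sphere carries a smooth function with at most $\cat W+3$ critical points.
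\end{abstract}
\maketitle

\section{Introduction}

Morse theory builds a manifold one handle at a time, and homology tells us how many handles to expect. If several handles may be attached at once, it is natural to count the stages of the construction instead. On closed manifolds this is the subject of Lusternik--Schnirelmann theory; see \cite{CLOT}. On manifolds with boundary there is a particularly simple kind of stage, a cobordism which is a product over one of its two ends.

Morse functions on manifolds with boundary go back to \cite{JR,Br,Haj} and were taken up again in \cite{KM}. Borodzik, N\'emethi and Ranicki \cite[Theorem 4.18]{BNR} proved the following splitting theorem. If an $(n+1)$-dimensional cobordism and its two ends have no closed components, then the cobordism is a union of $2n+1$ left and right products, one layer of interior $0$-handles and one layer of interior $(n+1)$-handles. An embedded version is due to Borodzik and Powell \cite{BP}, and the passage of critical points to and from the boundary was studied further in \cite{BM,BB}. The splittings of \cite{BNR,BP} are ordered by index, so the number of their pieces is governed by the dimension.

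In this paper we determine, up to a universal additive constant, the least number $\ell$ of products into which a given cobordism splits. Let $(\O,Y)$ be a connected cobordism with non-empty side $Y$, and let $e\in\{0,1,2\}$ be the number of its non-empty ends. We first show that interior handles are never needed and that $\ell\leqslant 2n+2-e$; see Theorem~\ref{thm:universal}. This is sharp for all $n$ and $e$.

Next, let $\kappa$ be the least number of open sets deformable into $Y$ which cover $\O$ outside a product region running from one end to the other. If an end is empty, $\kappa$ is the Schwarz genus of the inclusion $Y\subset\O$. Our main result, Theorem~\ref{thm:main}, says that for $n\geqslant2$
\[
2\kappa-e\ \leqslant\ \ell\ \leqslant\ 2\kappa+e+2\left\lfloor\frac{n+1-\kappa}{\lfloor n/2\rfloor}\right\rfloor .
\]
Together the two theorems give $2\kappa-2\leqslant\ell\leqslant2\kappa+6$ for all $n$. If both ends are empty, then $\ell\in\{2\kappa,2\kappa+2\}$ for $\kappa\geqslant3$, and $\ell=2\kappa$ for $2\kappa\geqslant n+4$. The equality $\ell=2\kappa$ fails in general. We do not obtain an exact formula for all cobordisms; see Remark~\ref{rem:open}.

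The method also applies to the least number $\Crit W$ of critical points of a smooth function on a closed manifold. Takens \cite{Ta} and Singhof \cite{Si} approached this number by filling $W$ with balls. Singhof showed that the least number of balls covering $W$ is given by the category, provided the category is large compared with the dimension divided by the connectivity; see also \cite{Mo,ST}. Cornea \cite{Co} obtained the bound $\cat W+2$ for $2$-connected $W$ after multiplying $W$ by a disk of large dimension. We prove $\Crit W\leqslant\cat W+3$ on $W$ itself, for all $W$ with $\cat W\geqslant2$; see Theorem~\ref{thm:crit}. We know of no earlier bound for $\Crit W-\cat W$ that is independent of the dimension.

Several of our tools are borrowed. Fillings are due to Takens and Singhof; a recent account is \cite{Sa}. Grouping barycentres by dimension goes back to Schwarz \cite{Sch}. Our colouring combines it with Singhof's idea of lowering the dimension of the sets in a covering, and with the usual proof of the product inequality for category. The additional idea here is to embed the tracks of the deformations in the walls of a filling and to drill them out. This turns a covering into a decomposition at the total cost of one extra piece.

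The paper is organized as follows. Section~\ref{S:universal} gives the bound in terms of the dimension. In Section~\ref{S:cat} we define $\kappa$ and prove the lower bound. Section~\ref{S:fill} relates splittings to fillings. The main theorem is proved in Section~\ref{S:main}, and closed manifolds are treated in Section~\ref{S:crit}.

\subsection{Notes on product cobordisms}\label{ss:notes}

A \emph{cobordism} $(\O,Y)$ is a compact smooth $(n+1)$-manifold with corners, $n\geqslant1$, with $\p\O=\S_0\cup Y\cup\S_1$. The \emph{ends} $\S_0,\S_1$ are disjoint, and $\S_i\cap Y=\p\S_i=M_i$. The ends may be empty or have closed components, and no orientation is required. We write $I=[0,1]$.

\begin{definition}
A cobordism is a \emph{left product} if, after smoothing corners, the pair $(\O,\S_0)$ is diffeomorphic to $(\S_0\times I,\S_0\times 0)$. A \emph{right product} is defined in the same way using $\S_1$. A \emph{splitting} of \emph{length} $s$ presents $(\O,Y)$ as a composition of $s$ cobordisms, each a left or a right product. The least length of a splitting is denoted by $\ell=\ell(\O,Y)$.
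\end{definition}

A component of $\O$ disjoint from $Y$ splits only if it is a trivial cobordism, and different components can be treated separately. So \emph{we assume that $\O$ is connected and $Y\neq\emptyset$}, and nothing more.

From Section~\ref{S:cat} on we work in the PL category, using a smooth triangulation of $\O$. Besides general position and the uniqueness of regular neighbourhoods, we need the following facts; see \cite{RS,Hu}. All polyhedra are compact.
\begin{itemize}
\item[(PL1)] If a manifold $N$ collapses to $L\subset\p N$, and $A$ is a regular neighbourhood of $L$ in $\p N$, then $(N,A)\cong(A\times I,A\times0)$. In particular, a cobordism which collapses to $\S_0$ is a left product. A collapsible manifold is a ball.
\item[(PL2)] If a $q$-manifold $N$ collapses to a polyhedron of dimension at most $a$, then $(N,\p N)$ is $(q-a-1)$-connected.
\item[(PL3)] Homotopic embeddings of a polyhedron of dimension at most $a$ in a closed manifold of dimension at least $2a+2$ are ambient isotopic.
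\end{itemize}
We also use two theorems of smoothing theory, valid in all dimensions \cite[Part I]{HM}.
\begin{itemize}
\item[(S1)] A proper bicollared PL hypersurface in a smooth manifold can be made smooth by a piecewise smooth isotopy (the product structure theorem).
\item[(S2)] A smoothing of a PL product $\S\times I$ is diffeomorphic, relative to $\S\times0$, to a product smoothing (concordance implies isotopy). In particular, a smoothing of a PL ball is a smooth disk.
\end{itemize}
Given a PL splitting, we apply (S1) to the hypersurfaces between its pieces and (S2) to the pieces, and obtain a smooth splitting of the same length. Conversely, smooth splittings can be triangulated. Hence $\ell$ is the same in both categories.

\section{Splitting without interior handles}\label{S:universal}

In this section Morse functions and half-handles are those of \cite{BNR}. We use the following results from that paper; their proofs do not involve orientations.
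\begin{itemize}
\item[(B1)] Crossing a boundary stable (unstable) critical point of index $k$ amounts to attaching a left (right) half-handle of index $k$, and conversely. A sequence of left (right) attachments is a left (right) product \cite[Section 2]{BNR}.
\item[(B2)] An interior critical point of index $k\in\{1,\dots,n\}$, alone on its level, can be replaced by one boundary stable and one boundary unstable point of index $k$, provided that its component of the level set meets $Y$ \cite[Theorem 3.1]{BNR}.
\item[(B3)] Critical points can be ordered by index, with the boundary stable points of each index preceding the boundary unstable ones \cite[Proposition 4.6]{BNR}.
\end{itemize}

\begin{theorem}\label{thm:universal}
The cobordism $(\O,Y)$ has a splitting
\[\O=R_0\cup L_1\cup R_1\cup\dots\cup L_n\cup R_n\cup L_{n+1},\]
where $L_k$ (respectively $R_k$) is given by a possibly empty sequence of left (respectively right) half-handles of index $k$. The piece $R_0$ can be omitted if $\S_0\neq\emptyset$, and $L_{n+1}$ can be omitted if $\S_1\neq\emptyset$. In particular $\ell\leqslant2n+2-e$.
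\end{theorem}

\begin{proof}
If an end is empty, we remove a small half-ball centred on $Y$. This half-ball serves as $R_0$ or $L_{n+1}$, and the corresponding end becomes a disk. So we may assume that both ends are non-empty.

\emph{Case $n\geqslant2$.} By (B1) and (B3) it suffices to build $\O$ from half-handles with indices in $\{1,\dots,n\}$, in any order. We remove three such parts from $\O$. After each removal we keep the same notation for what is left, which remains connected.

First join each closed component of $\S_1$ to $Y$ by an arc, and remove a neighbourhood of $\S_1$ and the arcs. This part consists of right half-handles of index $n$. Now $\S_1$ has no closed component.

Next choose disjoint arcs joining each component of $\S_0$ to each component of $Y$, and remove a neighbourhood of $\S_0$ and the arcs. This part consists of left half-handles of index $1$. Now $\S_0\cup Y$ is connected and each component of $Y$ meets $M_0$.

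Consequently $Y$ has a handle decomposition relative to $M_0$ with no $0$-handles. Thickening these handles into $\O$ gives right half-handles with indices in $\{1,\dots,n\}$. We remove them too. Now $Y=M_1\times I$, and $\S_0$ is connected with non-empty boundary.

On the remaining cobordism choose a Morse function with only interior critical points, with distinct critical values ordered by index, and with no points of index $0$ or $n+1$ \cite[Theorems 4.8 and 8.1]{Mi}. A regular level below all points of index $n$ arises from $\S_0$ by surgeries on spheres of codimension at least two, so it is connected and has non-empty boundary. Any other regular level arises from $\S_1$ by surgeries on $0$-spheres, so it has no closed component. Each critical level is a quotient of the regular level just below it. Thus every component of every level meets $Y$, and (B2) applies to all the critical points.

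\emph{Case $n=1$.} The surface $\O$ is obtained from collars of $\S_0$ and $\S_1$ by attaching bands along their inner sides. Call a band \emph{good} if it joins a collar of $\S_0$ to a collar of $\S_1$. Since $\O$ is connected, a good band exists. If a bad band exists as well, then some collar component carries feet of both kinds, and two such feet are adjacent. Sliding the bad foot over the good band makes the bad band good. So we may assume that all bands are good. Each collar component carries a foot, and cutting along the cocores of the bands gives $\O=L_1\cup R_1$.
\end{proof}

\section{The category of a cobordism}\label{S:cat}

\subsection{Categorical sets and tubes}

A trivial cobordism can be topologically complicated, so we have to disregard product regions.

\begin{definition}
A subset of $\O$ is \emph{categorical} if its inclusion is homotopic to a map into $Y$. Let $\cat(\O,Y)$ be the least number of open categorical sets covering $\O$.

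A \emph{tube} is an embedded product $T=S\times I\subset\O\sm Y$ with $T\cap\S_i=S\times i$ for $i=0,1$, where $S$ is a compact, possibly empty, $n$-manifold. The \emph{category} $\kappa$ of the cobordism is the least $k$ such that, for some tube $T$, the set $\cl(\O\sm T)$ is covered by $k$ open categorical sets.
\end{definition}

The number $\cat(\O,Y)$ is the Schwarz genus of $Y\subset\O$, a homotopy invariant of the pair. Clearly $1\leqslant\kappa\leqslant\cat(\O,Y)$, and $\kappa=\cat(\O,Y)$ if an end is empty. If an end is categorical, for instance a disk, then so is every tube, and $\kappa\geqslant\cat(\O,Y)-1$.

We recall two estimates of Schwarz \cite{Sch}. If $r$ cohomology classes of $\O$ vanish on $Y$ and have non-zero product, then $\cat(\O,Y)\geqslant r+1$. If $(\O,Y)$ is $c$-connected, then
\begin{equation}\label{eq:schwarz}
\cat(\O,Y)\leqslant\lfloor n/(c+1)\rfloor+1,
\end{equation}
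because $\O$ deformation retracts to an $n$-dimensional complex. Taking $c=0$ gives $\kappa\leqslant n+1$.

\subsection{A lower bound for the length}

\begin{proposition}\label{prop:lower}
We have $\ell\geqslant2\kappa-e$. If $e=0$, then $\ell$ is even.
\end{proposition}

\begin{proof}
Two consecutive products of the same type form a product of that type. So the types alternate in a shortest splitting.

Suppose first that $\O$ is a composition of $s$ slabs, each consisting of a left product followed by a right product. We claim that $\kappa\leqslant s$. The $i$-th slab has the form
\[\S'\times[i-1,i-\tfrac12]\ \cup_{\S}\ \S''\times[i-\tfrac12,i],\]
where the middle level $\S$ is embedded in the interiors of both $\S'$ and $\S''$. Let $S_i$ be $\S$ with an open collar of its boundary removed. Let $P_i$ be the closure of the complement of the cylinder $S_i\times[i-1,i]$ in the slab. Sliding to height $i-\frac12$ and then shrinking the collar shows that $P_i$ is categorical.

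The fibres of consecutive cylinders fit together into vertical segments. Let $U_i$ be the union of $P_i$ and all vertical segments outside the $i$-th slab which have an endpoint on $P_i$. Sliding along the segments deforms $U_i$ into $P_i$. Hence the polyhedron $U_i$ is categorical, and so is an open neighbourhood $U_i'$ of it.

A point outside $\bigcup U_i$ lies on a vertical segment which runs from $\S_0$ to $\S_1$ through the interiors of all the $S_i$. These segments fill an open set $S^\circ\times[0,s]\subset\O\sm Y$. The compact set $\O\sm\bigcup U_i'$ therefore lies in $\Int S\times[0,s]$ for some compact $n$-manifold $S\subset S^\circ$. This proves the claim.

Any alternating splitting takes the above form after adding at most one trivial piece at each end. So $2\kappa\leqslant\ell+2$, which settles the case $e=2$.

Suppose that $\S_0=\emptyset$; the case $\S_1=\emptyset$ is symmetric. A shortest splitting then begins with a right product, and we regard it as preceded by an empty left product. If the last piece is a left product, we discard it, since $\O$ deformation retracts onto the rest. The claim gives $\kappa=\cat(\O,Y)\leqslant\lceil\ell/2\rceil$. If also $\S_1=\emptyset$, the last piece must be a left product, so $\ell$ is even.
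\end{proof}

\begin{example}\label{ex:torus}
Let $\O$ be the $(n+1)$-torus with an open ball removed, and let $Y=\p\O$. There are $n$ classes in $H^1(\O)$ which vanish on $Y$ and have non-zero product. So $\kappa=n+1$ and $\ell\geqslant2n+2$.

Now declare $e$ disjoint disks in $\p\O$ to be ends. Capping each of them with a half-handle recovers the previous cobordism, so $\ell\geqslant2n+2-e$. Hence Theorem~\ref{thm:universal} is sharp for all $n$ and $e$. For $e=2$ this example satisfies the hypotheses of \cite[Theorem 4.18]{BNR}.
\end{example}

\section{Fillings and prisms}\label{S:fill}

\subsection{Operations on fillings}\label{ss:operations}

\begin{definition}
A \emph{filling} of $\O$ is a finite covering by subpolyhedra, called \emph{pieces}, with the following property. Any $p\geqslant1$ pieces and any $q\geqslant0$ of the faces $\S_0,Y,\S_1$ intersect in a possibly empty manifold of dimension $n+2-p-q$, whose boundary is its intersection with the remaining pieces and faces.

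The intersection of two pieces is a \emph{wall}. The union of the walls of a piece $N$ is its frontier $\Fr N$.
\end{definition}

Pieces may be empty or disconnected. We use three operations on fillings.

\smallskip
\emph{Merging.} Two pieces can be replaced by their union.

\smallskip
\emph{Carving.} Let $E\subset\O$ be a polyhedron. Triangulate $\O$ so that the pieces and faces are subcomplexes and $E$ is a full subcomplex. Let $U$ be a derived neighbourhood of $E$. The frontier of $U$ has a bicollar respecting all subcomplexes. Hence $U$ and the sets $N'=\cl(N\sm U)$, for all pieces $N$, form a filling.

Suppose that $E\cap N\subset\p N$, and let $R=U\cap\p N$. By uniqueness of regular neighbourhoods, $U\cap N=R\times I$ for a suitable collar of $\p N$. This gives the following property.
\begin{equation}\label{eq:carve}
\parbox{0.84\textwidth}{\emph{There is a homeomorphism $N\to N'$ which carries $R$ onto $N'\cap U$ and is the identity on the rest of $\p N$.}}
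\end{equation}

\smallskip
\emph{Separating two sheets.} Let $g$ be a PL map of a polyhedron into the union of the walls. Suppose that $x$ is an isolated double point of $g$ in the interior of a wall $N\cap\widetilde N$. Carve out a small ball $B$ around $x$, in a triangulation for which $g$ is simplicial, and merge $B$ with any third piece. It becomes a new component of that piece.

The $n$-disk $D=B\cap N\cap\widetilde N$ has the same boundary as the two disks $\p B\cap N$ and $\p B\cap\widetilde N$. The set $g^{-1}(D)$ consists of two disjoint cones. On the first cone compose $g$ with a homeomorphism $D\to\p B\cap N$, and on the second with a homeomorphism $D\to\p B\cap\widetilde N$, both fixed on $\p D$. The new map takes values in the walls of the new filling and has one double point fewer.

\subsection{From prisms to products}

A piece $P$ is a \emph{prism} if $P\cong A\times I$ with $P\cap\p\O=A\times0\subset\Int Y$. Then $\Fr P=A\times1\cup\p A\times I$, so that
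\begin{equation}\label{eq:prism}
(P,\Fr P)\cong(\Fr P\times I,\Fr P\times0).
\end{equation}
A \emph{collar} of $\S_i$ is a piece $\S_i\times I$ which meets $\S_i$ in $\S_i\times0$, meets $Y$ in $M_i\times I$, and misses the other end.

\begin{proposition}\label{prop:prisms}
If $\O$ is filled by collars $C_0,C_1$ of its ends and by prisms $P_1,\dots,P_p$, then $\ell\leqslant2p-2+e$.
\end{proposition}

\begin{proof}
Order the pieces as $C_0,P_1,\dots,P_p,C_1$. Write $\Fr P_j=\Phi_j^-\cup\Phi_j^+$, where $\Phi_j^-$ is the intersection of $P_j$ with the earlier pieces and $\Phi_j^+$ is its intersection with the later ones. These are $n$-manifolds meeting in an $(n-1)$-manifold. By \eqref{eq:prism} we can cut $P_j$ into
\[H_{2j-1}=\Phi_j^-\times I\qquad\text{and}\qquad H_{2j}=\Phi_j^+\times I.\]
Put $H_0=C_0$ and $H_{2p+1}=C_1$. For $0\leqslant t\leqslant2p$, the unions $H_0\cup\dots\cup H_t$ and $H_{t+1}\cup\dots\cup H_{2p+1}$ are manifolds. They meet in a proper hypersurface $G_t$ with boundary in $Y$.

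The hypersurfaces $G_t$ overlap. To separate them, consider
\[\widetilde\O=\bigcup_{t=0}^{2p+1}H_t\times\{t\}\ \cup\ \bigcup_{t=0}^{2p}G_t\times[t,t+1]\ \subset\ \O\times\R.\]
This space arises from $\O$ by inserting collars along $G_0,G_1,\dots,G_{2p}$ in turn. So it is isomorphic to $\O$ as a cobordism. Cut it at the heights $t+\frac12$. The first and the last part are trivial cobordisms.

The part containing $H_{2j-1}$ collapses to its lower end: collapse its upper collar, then collapse $\Phi_j^-\times I$ to $\Phi_j^-\subset G_{2j-2}$, and then collapse its lower collar. By (PL1) it is a left product. Symmetrically, the part containing $H_{2j}$ is a right product. This gives $2p$ products. The first one is empty if $\S_0=\emptyset$, and the last one is empty if $\S_1=\emptyset$.
\end{proof}

\section{Splittings of nearly minimal length}\label{S:main}

We now state the main result.

\begin{theorem}\label{thm:main}
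Let $(\O,Y)$ be a connected cobordism of dimension $n+1\geqslant3$ with $Y\neq\emptyset$. Let $e$ be the number of its non-empty ends and $\kappa$ its category. Then
\[2\kappa-e\ \leqslant\ \ell(\O,Y)\ \leqslant\ 2\kappa+e+2\delta,\qquad\text{where}\quad\delta=\left\lfloor\frac{n+1-\kappa}{\lfloor n/2\rfloor}\right\rfloor.\]
\end{theorem}

The first inequality is Proposition~\ref{prop:lower}. The second is proved in Sections~\ref{ss:assuming} to~\ref{ss:proofprop}. Throughout we put
\begin{equation}\label{eq:am}
a=\lfloor n/2\rfloor-1,\qquad m=\kappa+\delta .
\end{equation}
Thus $2a+2\leqslant n$. If $n$ is even, then $m\geqslant3$, since $\delta=2$ for $\kappa=1$ and $\delta=1$ for $\kappa=2$.

\subsection{About the proof}

We replace the $\kappa$ categorical sets by $m$ pieces of a filling, each of which collapses to a categorical polyhedron of dimension at most $a$. The track of the deformation of such a polyhedron into $Y$ runs through the other pieces, and drilling it out would change their topology. But the pieces are thin enough for all the tracks to be pushed into the walls and embedded there. Drilling along the walls does not change the pieces, by \eqref{eq:carve}, and it connects each of them to $Y$. They become prisms, and what is left of the drilled region is one more prism.

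\subsection{Proof of Theorem~\ref{thm:main}, given a special filling}\label{ss:assuming}

We shall consider fillings by collars $C_0,C_1$ and pieces $N_1,\dots,N_m,N_\infty$. For such a filling, $Q$ denotes the union of the walls between pieces other than $N_\infty$. The following result is proved in Section~\ref{ss:proofprop}.

\begin{proposition}\label{prop:special}
There exist such a filling and a polyhedron $Z\subset Q\sm N_\infty$ with these properties.
\begin{itemize}
\item[(a)] $N_\infty$ is a disjoint union of balls in $\Int\O$. The set $Q$ is connected, and it meets $Y$ and each of these balls.
\item[(b)] $Y\cup Z$ collapses to $Y$.
\item[(c)] For $1\leqslant j\leqslant m$, the piece $N_j$ collapses to a subpolyhedron of $Z$.
\end{itemize}
\end{proposition}

Assuming this, we finish the proof of Theorem~\ref{thm:main}. Triangulate so that $Z$, $Y$ and the pieces are subcomplexes. In the $1$-skeleton of $Q$, contract the part lying in $Y\cup Z$ to a point, and contract the part lying in each ball of $N_\infty$ to a point. By (a) the resulting graph is connected. Let $\Gamma\subset Q$ be the union of the edges of a maximal tree in it, and put
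\[E=Y\cup Z\cup\Gamma\cup N_\infty.\]
Removing the leaves of the tree one at a time collapses $E$ to $Y\cup Z$. So $E$ collapses to $Y$ by (b).

Carve out a neighbourhood $U$ of $E$. It is a regular neighbourhood of $Y$, hence a collar. We write $U=Y'\times I$, with $\Fr U=Y'=Y'\times0$, with $Y=Y'\times1$, and with $U\cap(\S_0\cup\S_1)=\p Y'\times I$. The set $E$ meets $C_0,C_1,N_1,\dots,N_m$ only in their boundaries, so \eqref{eq:carve} applies to all these pieces.

By (c) and \eqref{eq:carve}, the piece $N_j'=\cl(N_j\sm U)$ collapses to a polyhedron in the interior of the wall $N_j'\cap Y'$. Let $A_j$ be a regular neighbourhood of this polyhedron in the interior of that wall. By (PL1) we have $(N_j',A_j)\cong(A_j\times I,A_j\times0)$. Therefore
\[P_j=N_j'\cup(A_j\times I),\qquad A_j\times I\subset U,\]
is a prism.

Likewise $C_i'=\cl(C_i\sm U)$ collapses to $C_i'\cap\S_i$. Let $B_i$ be a thin collar of $Y'\cap\S_i$ in $Y'$. Then $C_i'\cup(B_i\times I)$ is a manifold which collapses to $\S_i$ and meets $Y$ in a collar of $M_i$. So it is a collar of $\S_i$. The rest of $\O$ is the prism
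\[P_{m+1}=\cl\bigl(Y'\sm(B_0\cup B_1\cup A_1\cup\dots\cup A_m)\bigr)\times I.\]
We have filled $\O$ by two collars and $m+1$ prisms. Proposition~\ref{prop:prisms} gives $\ell\leqslant2m+e$, as required. \qed

\subsection{A filling with thin pieces}\label{ss:thin}

Choose a tube $T=S\times I$ and open categorical sets $U_0,\dots,U_{\kappa-1}$ covering $\cl(\O\sm T)$. Let $C_0$ be the union of a thin collar of $\S_0$ and $S\times[0,\frac12]$. Let $C_1$ be the union of a thin collar of $\S_1$ and $S\times[\frac12,1]$. These are again collars. Together with $X=\cl(\O\sm(C_0\cup C_1))$ they fill $\O$, and the sets $U_i$ cover $X$.

\begin{lemma}\label{lem:thin}
There is a filling of $\O$ by $C_0,C_1,N_1,\dots,N_m,N_\infty$ such that, for $1\leqslant j\leqslant m$:
\begin{itemize}
\item[(F1)] $N_\infty$ is a disjoint union of balls in the interior of $X$;
\item[(F2)] $N_j$ collapses to a categorical polyhedron $K_j$ of dimension at most $a$;
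\item[(F3)] $N_j\cap Y$ and $N_j\cap N_\infty$ collapse to polyhedra of dimension at most $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Triangulate $X$ so that its intersections with $C_0$, $C_1$ and $Y$ are subcomplexes. Choose the triangulation so fine that the closed star of each vertex $v$ lies in some set $U_{\lambda(v)}$. For a simplex $\sigma$, let $\lambda(\sigma)$ be the largest value of $\lambda$ on its vertices. Then $\sigma\subset U_{\lambda(\sigma)}$.

Put $w=n+1-\kappa\geqslant0$. For $\dim\sigma\leqslant n$ define
\begin{align*}
c(\sigma)&=\min\bigl\{\dim\sigma,\ \max\{\lambda(\sigma),\dim\sigma-w\}\bigr\},\\
\chi(\sigma)&=1+c(\sigma)+\left\lfloor\frac{\dim\sigma-c(\sigma)}{a+1}\right\rfloor .
\end{align*}
We have $0\leqslant c(\sigma)\leqslant\kappa-1$ and $0\leqslant\dim\sigma-c(\sigma)\leqslant w$. Hence $1\leqslant\chi(\sigma)\leqslant m$. We call $\chi(\sigma)$ the colour of $\sigma$, and give the $(n+1)$-simplices the colour $\infty$.

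We claim that if $\sigma$ is a proper face of $\tau$ and they have the same colour, then
\begin{equation}\label{eq:colour}
\lambda(\sigma)=\lambda(\tau)\quad\text{and}\quad\dim\tau-\dim\sigma\leqslant a.
\end{equation}
Both $\lambda$ and $c$ are monotone under inclusion, so $s=c(\tau)-c(\sigma)\geqslant0$. If $s\geqslant1$, then in passing from $\sigma$ to $\tau$ the quantity $\dim-c$ drops by at most $s-1$. This would give $\chi(\tau)>\chi(\sigma)$. Hence $c(\sigma)=c(\tau)=:c$, and the second part of \eqref{eq:colour} follows from the formula for $\chi$.

For the first part, $c\leqslant\dim\sigma<\dim\tau$ shows that $c=\max\{\lambda(\tau),\dim\tau-w\}$. Thus $c\geqslant\lambda(\tau)$ and $c>\dim\sigma-w$. The definition of $c(\sigma)$ now forces $\lambda(\sigma)\geqslant c$. So $\lambda(\sigma)=\lambda(\tau)$, and the claim is proved.

Let $K_j$ be the full subcomplex of the barycentric subdivision spanned by the barycentres of colour $j$. By \eqref{eq:colour}, for $j\leqslant m$ it has dimension at most $a$, and each of its components lies in a single $U_i$. So it is categorical.

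Let $N_j$ be the derived neighbourhood of $K_j$ in the second barycentric subdivision of $X$, that is, the union of the cells dual to its vertices. Together with $C_0$ and $C_1$ these sets form a filling, and (F1) and (F2) hold. The set $N_j\cap Y$ is a derived neighbourhood of $K_j\cap Y$. Finally, let $B$ be the ball of $N_\infty$ inside an $(n+1)$-simplex $\sigma$. Pseudo-radial projection identifies $N_j\cap\p B$ with the derived neighbourhood of $K_j\cap\p\sigma$ in $\p\sigma$. This proves (F3).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:special}}\label{ss:proofprop}

We start from the filling of Lemma~\ref{lem:thin} and put $\O^\circ=\cl(\O\sm N_\infty)$. We need three lemmas.

\begin{lemma}\label{lem:conn}
The pairs $(N_j,N_j\cap Q)$ for $1\leqslant j\leqslant m$, as well as $(Y,Y\cap Q)$ and $(\O^\circ,Q)$, are $(a+1)$-connected.
\end{lemma}

\begin{proof}
We have $n-a-1\geqslant a+1$. By (PL2), (F2) and (F3), each of the manifolds $N_j$, $N_j\cap Y$ and $N_j\cap N_\infty$ is therefore $(a+1)$-connected relative to its boundary. The manifold $\p N_j$ is obtained from $N_j\cap Q$ by attaching $N_j\cap Y$ and $N_j\cap N_\infty$ along their boundaries. This gives the first statement.

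Next, $Y$ is obtained from $Y\cap Q$ by attaching the manifolds $N_j\cap Y$ along their boundaries, and the collars $M_i\times I$ along $M_i\times1$. Similarly, $\O^\circ$ is obtained from $Q$ by attaching each $N_j$ along $N_j\cap Q$ and each $C_i$ along $\S_i\times1$. The other two statements follow.
\end{proof}

In particular $Q$ is connected and meets $Y$. It also meets every ball of $N_\infty$, because by (F3) the manifolds $N_j\cap N_\infty$ have no closed components.

The set $Q$ is not a manifold, so general position in it needs an argument.

\begin{lemma}\label{lem:embed}
Let $J$ be a polyhedron of dimension at most $a+1$. Let $J_1,\dots,J_m,J'$ be disjoint subpolyhedra of dimension at most $a$. Let $h\colon J\to Q$ be a map with $h(J_j)\subset N_j$ and $h(J')\subset Y$. Then there is a PL map $g\colon J\to Q\sm N_\infty$ such that:
\begin{itemize}
\item[(i)] $g^{-1}(Y)=J'$ and $g(J_j)\subset\p N_j$, and $g|_{J_j}$ is homotopic to $h|_{J_j}$ in $N_j$;
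\item[(ii)] $g$ is injective except for finitely many double points, which lie in the interiors of walls and off the images of the $J_j$;
\item[(iii)] there are no double points if $n$ is odd.
\end{itemize}
\end{lemma}

\begin{proof}
Put $z=a+1$, so that $2z\leqslant n$. Triangulate $Q$ so that its intersections with the pieces and with $Y$ are subcomplexes.

For each piece $N\neq N_\infty$ choose a collar of $N\cap Q$ in $N$, compatible with $\p\O^\circ$. Projection along these collars is a PL retraction $r$ of a neighbourhood of $Q$ in $\O^\circ$ onto $Q$. It preserves the pieces, the boundary and the interior of $\O^\circ$. Moreover $\dim r^{-1}(\tau)\leqslant\dim\tau+1$ for each simplex $\tau$ of $Q$.

Perturb $h$ inside this neighbourhood to a non-degenerate PL map which sends $J'$ to $Y$, sends $J\sm J'$ to $\Int\O^\circ$, and sends $J_j$ to $\Int N_j$. Take it in general position with respect to all the sets $r^{-1}(\tau)$, in $Y$ as well as in $\Int\O^\circ$. Let $f$ be its composition with $r$. Then $f$ satisfies (i), avoids $N_\infty$, and
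\begin{equation}\label{eq:transverse}
\dim f^{-1}(\tau)\leqslant\dim\tau+z-n\quad\text{for every simplex $\tau$ of $Q$.}
\end{equation}

Triangulate $J$ so that the $J_j$, $J'$ and all the sets $f^{-1}(\tau)$ are subcomplexes. Then $f$ maps each open simplex $\zeta$ of $J$ into a single open simplex of $Q$, which we call its \emph{carrier}. Let $g$ send the barycentre of $\zeta$ to a generic point of the carrier, and extend $g$ linearly over the barycentric subdivision. The maps $f$ and $g$ send each point to the same open simplex of $Q$. So $g$ also satisfies (i) and avoids $N_\infty$.

Consider two open simplices of the subdivision, possibly equal, with the same carrier $\tau$. Take any set of their vertices, and let $i$ be the dimension of the face of $\tau$ spanned by the carriers of these vertices. By \eqref{eq:transverse} the set has at most $2(i+z-n+1)$ elements. Its size is therefore at most $i+1$, with one exception: $i=n=2z$, and the set consists of all the vertices of two disjoint $z$-simplices.

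Generic vectors with prescribed supports are linearly independent if any $q$ of the supports together contain at least $q$ coordinates; this is Hall's marriage theorem. Apply this to barycentric coordinates in $\tau$. Outside the exceptional case, the images of all the vertices of the two simplices are affinely independent. So $g$ is injective on their union.

In the exceptional case any $n+1$ of the $n+2$ vertices have independent images. The two images then meet in at most one point, which is interior to the $n$-simplex $\tau$. No third simplex passes through that point, since its top vertex is placed generically in $\tau$. The open $z$-simplices are disjoint from the $J_j$, so (ii) and (iii) follow.
\end{proof}

\begin{lemma}\label{lem:collapse}
Let an $(n+1)$-manifold $N$ collapse to a polyhedron $K$ of dimension at most $a$. If an embedding $g\colon K\to\p N$ is homotopic in $N$ to the inclusion, then $N$ collapses to $g(K)$.
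\end{lemma}

\begin{proof}
Pushing along a collar, we may assume that $K\subset\Int N$, so that $N$ is a regular neighbourhood of $K$. Since $2(a+1)<n+1$, the inclusion extends to an embedding of $K\times I$ in $\Int N$, with $K=K\times0$.

Take a triangulation in which $K\times I$ is a subcomplex and $K$ is full. The derived neighbourhood of $K$ collapses, cell by cell, to its intersection with $K\times I$. This intersection is a regular neighbourhood of $K\times0$ in $K\times I$, so it collapses to its frontier, which is a copy of $K$. By uniqueness of regular neighbourhoods, $N$ collapses to $g_0(K)$ for some embedding $g_0\colon K\to\p N$ homotopic to the inclusion.

By (PL2) the maps $g_0$ and $g$ are homotopic in $\p N$. By (PL3) they are ambient isotopic in $\p N$, and the isotopy extends over $N$.
\end{proof}

We can now prove Proposition~\ref{prop:special}. Let $K$ be the disjoint union of $K_1,\dots,K_m$. By (F2) there is a homotopy $h\colon K\times I\to\O$ from the inclusion to a map into $Y$.

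Using Lemma~\ref{lem:conn}, deform $h|_{K_j\times0}$ within $N_j$ into $N_j\cap Q$, and deform $h|_{K\times1}$ within $Y$ into $Y\cap Q$. Keeping these fixed, move $h$ off the centres of the balls of $N_\infty$, hence into $\O^\circ$, and then into $Q$. Apply Lemma~\ref{lem:embed} with
\[J=K\times I,\qquad J_j=K_j\times0,\qquad J'=K\times1.\]
By Lemma~\ref{lem:collapse}, each $N_j$ collapses to $g(K_j\times0)$.

If $g$ has double points, then $n$ is even and $m\geqslant3$. At each double point we separate the two sheets as in Section~\ref{ss:operations}. We merge the small ball with one of $N_1,\dots,N_m$ which does not contain the double point. Now $g$ is an embedding, and we put $Z=g(K\times I)$.

These changes preserve the collars and property (a). Property (b) holds because $Z\cap Y=g(K\times1)$. By \eqref{eq:carve}, the old components of $N_j$ still collapse to $g(K_j\times0)$. Each new component is a ball which meets $Z$, so it collapses to a point of $Z$. This gives (c), and the proof of Theorem~\ref{thm:main} is complete. \qed

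\subsection{The estimate revisited}

We have $\delta=0$ exactly when $2\kappa\geqslant n+4$. We have $\delta\leqslant1$ when $\kappa\geqslant3$, and $\delta\leqslant2$ unless $n=3$ and $\kappa=1$. In this last case, and also for $n=1$, Theorem~\ref{thm:universal} gives $\ell\leqslant8$. Combining these remarks with \eqref{eq:schwarz}, we obtain the following.

\begin{corollary}\label{cor:main}
Let $n\geqslant1$.
\begin{itemize}
\item[(a)] We always have $2\kappa-2\leqslant\ell\leqslant2\kappa+6$.
\item[(b)] If $\kappa\geqslant3$, then $2\kappa-e\leqslant\ell\leqslant2\kappa+e+2$.
\item[(c)] Suppose that both ends are empty, so that $\kappa=\cat(\O,\p\O)$. If $\kappa\geqslant3$, then $\ell\in\{2\kappa,2\kappa+2\}$. If $2\kappa\geqslant n+4$, then $\ell=2\kappa$.
\item[(d)] If $(\O,Y)$ is $c$-connected, then $\ell\leqslant2\lfloor n/(c+1)\rfloor+8$.
\end{itemize}
\end{corollary}

\begin{example}
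Let $\O$ be a product of $q\geqslant2$ spheres $S^{c+1}$ with an open ball removed, and let $Y=\p\O$. Cup products give $\ell\geqslant2q=2\lfloor n/(c+1)\rfloor+2$. So (d) is sharp up to the additive constant.

Next let $\O$ be the connected sum of the manifolds $S^i\times S^{n+1-i}$ for $1\leqslant i\leqslant n$, with an open ball removed, and take two disks as ends. Then $\O$ has homology in every degree from $1$ to $n$, so a splitting ordered by index needs half-handles of all these indices. But $\O$ is homotopy equivalent to a wedge of spheres. Hence $\kappa\leqslant2$ and $\ell\leqslant10$ for all $n$.
\end{example}

\begin{example}\label{ex:contractible}
Let $\O$ be contractible with $Y=\p\O$ not simply connected. Then $\kappa=1$. If $\ell$ were $2$, we would have $\O\cong\S\times I$ with $\S$ contractible. Then $Y$ would be the double of $\S$, which is simply connected. Hence $\ell\geqslant2\kappa+2$.
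\end{example}

\begin{remark}\label{rem:open}
Two questions remain open. We do not know whether the value $2\kappa+2$ occurs in Corollary~\ref{cor:main}(c). Also, when both ends are non-empty the definition of $\kappa$ involves embedded tubes. It agrees with the homotopy invariant $\cat(\O,Y)$ up to $1$ if an end is categorical, but we have no purely homotopical description of it in general.
\end{remark}

\section{Critical points on closed manifolds}\label{S:crit}

We use the usual normalization: $\cat W+1$ is the least number of open sets, null-homotopic in $W$, which cover $W$. The Lusternik--Schnirelmann theorem says that $\Crit W\geqslant\cat W+1$.

\begin{theorem}\label{thm:crit}
Let $W$ be a closed connected smooth manifold with $\cat W\geqslant2$. Then $\Crit W\leqslant\cat W+3$.
\end{theorem}

The closed manifolds of category $1$ are the homotopy spheres. Outside dimension four they have $\Crit W=2$, so the inequality holds for them too.

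Write $\dim W=n+1$. We begin with a lemma which is essentially due to Takens and Singhof \cite{Ta,Si}.

\begin{lemma}\label{lem:takens}
If $W$ is filled by $p$ pieces, each a disjoint union of balls, then $\Crit W\leqslant p$.
\end{lemma}

\begin{proof}
The union of the boundaries of all the balls is connected. So for any non-empty piece $N$ we can choose, as in Section~\ref{ss:assuming}, a graph $\Gamma$ in this union such that $N\cup\Gamma$ is collapsible. Carving out a neighbourhood of $N\cup\Gamma$ replaces $N$ by one ball. The other pieces remain unions of balls by \eqref{eq:carve}. Thus we may assume that every piece is a ball.

Let $W_j$ be the union of the first $j$ balls. Apply (S1) and (S2) for $j=p,p-1,\dots,1$, smoothing corners each time. We find that $W_j$ is obtained from $W_{j-1}$ by gluing a smooth disk $D^{n+1}$ along a compact $n$-manifold $A\subset S^n$.

Choose $u\colon S^n\to\R$ with regular value $0$ and $A=\{u\leqslant0\}$. The smooth function
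\[F(x)=\exp(1-1/|x|)\,u(x/|x|),\qquad F(0)=0,\]
has the origin as its only critical point. Indeed, its radial derivative is non-zero where $u\neq0$, and $du\neq0$ where $u=0$.

For small $\varepsilon>0$ put $H=\{|x|\leqslant1,\ |F|\leqslant\varepsilon\}$. This set is star-shaped, and after smoothing corners the pair $(H,H\cap F^{-1}(-\varepsilon))$ is diffeomorphic to $(D^{n+1},A)$. Its side $H\cap S^n$ is $\p A\times[-\varepsilon,\varepsilon]$, on which $F$ is the projection. Glue $H$ along this side to $(\p W_{j-1}\sm\Int A)\times[-\varepsilon,\varepsilon]$. We obtain a cobordism whose union with $W_{j-1}$ is $W_j$. It carries a function with one critical point which is constant on each end. Stacking these functions proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
The handles of a triangulation, grouped by index, form a filling by $n+2$ unions of balls. This settles the case $\cat W=n+1$.

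Otherwise put $\kappa=\cat W+1$, so that $3\leqslant\kappa\leqslant n+1$, and define $a$ and $m$ by \eqref{eq:am}. Then $3\leqslant m\leqslant\cat W+2$. By Lemma~\ref{lem:takens} it suffices to fill $W$ by $m+1$ unions of balls.

\emph{Step 1: cones in the walls.} Lemmas~\ref{lem:thin}, \ref{lem:conn} and~\ref{lem:embed} apply unchanged to $\O=X=W$, with $Y$ and the collars empty and with `categorical' meaning null-homotopic. Repeat the end of Section~\ref{ss:proofprop}, with the cone on each non-empty $K_j$ in place of $K_j\times I$.

We obtain a filling $N_1,\dots,N_m,N_\infty$ and disjoint embedded cones $Z_j\subset Q\sm N_\infty$. Each $N_j$ is the disjoint union of some balls and of a part $N_j^0$ which collapses to the base of $Z_j$. Carve out a neighbourhood of $\bigcup Z_j$. Its components $O_j\supset Z_j$ are balls, and we merge them with $N_\infty$. By \eqref{eq:carve}, the pieces $N_j'$ that remain are homeomorphic to the $N_j$.

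\emph{Step 2: a second cone, disjoint from $N_j'$ except at its base.} Let $V_j=\cl(W\sm N_j)$, with $N_j$ as it was before the carving. Since $Z_j$ lies in the walls, it lies in $V_j$, and its base lies in $\p V_j$.

We have $2(a+1)<n+1$ and $a+(a+1)<n$. So the inclusion of $Z_j$ in $V_j$ can be perturbed to a map into $O_j\sm Z_j$, with the base staying in $\p V_j$. The radial retraction $O_j\sm Z_j\to\p O_j$ respects subcomplexes. Composing with it gives a map of the cone into the $n$-manifold $\p O_j\cap V_j$, which sends the base to the boundary $\p O_j\cap\p N_j$.

Make this map proper and put it in general position. It is then an embedding except for finitely many double points. They lie off the base, in the interiors of walls $O_j\cap N_i'$ with $i\neq j$. Separate the sheets at each of them, merging the small ball with a piece $N_l'$ with $l\in\{1,\dots,m\}\sm\{i,j\}$.

The result is a family of disjoint embedded cones $Z_j^*$ in the walls, such that $Z_j^*$ meets $N_j'$ exactly in its base. This base is homotopic in $\p N_j$ to the base of $Z_j$. By Lemma~\ref{lem:collapse} and \eqref{eq:carve}, the part of $N_j'$ corresponding to $N_j^0$ collapses to the base of $Z_j^*$. The other components of $N_j'$ are balls.

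\emph{Step 3: balls.} It follows that every component of $N_j'\cup Z_j^*$ is collapsible. Carve out a neighbourhood of $\bigcup Z_j^*$ and merge the component around $Z_j^*$ with $N_j'$. The union of $N_j'$ with this component is a manifold whose components are collapsible, so they are balls. The other cones meet it only in its boundary, and all the cones meet $N_\infty$ only in its boundary. By \eqref{eq:carve}, all $m+1$ pieces are now disjoint unions of balls.
\end{proof}

\end{document}
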